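# On diffusion in a fast random planar flow: Brownian motion time changed by a local time at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Brownian particle is carried by a steady incompressible planar flow of speed $1/\varepsilon$, whose stream function interpolates independent random values on the triangular lattice. We prove that its displacement, divided by a factor of order $\varepsilon^{-5/13}$, converges to a Brownian motion run by an independent singular clock. The clock is the local time at infinity of the averaged motion on the tree of streamlines. It grows on a set of dimension $1/3$, in place of the $1/2$ known for periodic cellular flows.

## 1 Introduction

A dye in a rapidly stirred fluid moves quickly along the streamlines and slowly across them. In the plane, the standard model is

$$dX^\varepsilon(t)=\varepsilon^{-1}b(X^\varepsilon(t))\,dt+\sqrt2\,dW(t),\qquad b=-J\nabla\psi, \tag{1.1}$$

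where $\psi$ is the stream function and $J$ is the rotation by $\pi/2$.

Two limits are classical. As $\varepsilon\to0$, the streamline occupied by the particle converges, within a bounded family of closed streamlines, to a diffusion on a graph [FW]. For fixed $\varepsilon$ and $t\to\infty$, the motion homogenizes, with an effective diffusivity $D_\varepsilon$ ([Os], [JKO]). Neither limit describes the large displacements made in a time of order one.

For periodic cellular flows these displacements are understood. There $D_\varepsilon$ is of order $\varepsilon^{-1/2}$ ([FP94], [Ko]). Hairer, Koralov and Pajor-Gyulai [HKP] proved that $\varepsilon^{1/4}X^\varepsilon$ converges to a Brownian motion time changed by the local time of the averaged diffusion at the separatrices. On shorter time scales the limit is a fractional kinetic process of index $1/2$ [HIKNP]. Both results rest on periodicity and on a connected network of separatrices.

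A disordered flow has no such network. Its streamlines are bounded, and the long ones are hulls of near-critical percolation clusters. Gruzinov, Isichenko and Kalda predicted from this picture that $D_\varepsilon$ is of order $\varepsilon^{-10/13}$ ([GIK], [Is]). Fannjiang and Papanicolaou [FP97] derived that order under percolation hypotheses. The general theory of high-contrast homogenization ([AK], [AKL]) bounds the scale beyond which the homogenized description applies. To our knowledge, the limit of the displacement on the averaging time scale has remained unknown for every flow of this kind.

In this paper we find that limit for the percolation flow on the triangular lattice. The guiding idea comes from Pajor-Gyulai and Salins [PS]. If displacement accumulates only while a driving process is in a thin set, then it should be measured by the local time of that set, and it is Gaussian given this local time. In [PS] the thin set is a neighborhood of the origin. Here it is the union of the very long streamlines, which recedes to the point at infinity of the tree of streamlines.

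The scales can be guessed as follows. Streamlines of diameter $n$ have length $n^{7/4}$ and form bundles of width $n^{-3/4}$. A bundle has resistance $n^{-5/2}$ and encloses an area $n^2$, so passing from scale $n$ to scale $2n$ takes a mean time $n^{-1/2}$. These times are summable over dyadic scales, and the averaged motion explodes. Averaging breaks down when the circulation time $\varepsilon n^{7/4}$ reaches the squared width $n^{-3/2}$, that is, at $n=\varepsilon^{-4/13}$. We show that just above this scale the steady equation already homogenizes, uniformly in $\varepsilon$. The small vortices remain in the limit as traps.

Section 2 states the results. Section 3 derives an oscillation inequality from percolation estimates, and Section 4 applies it to the steady equation. The clock is analyzed in Section 5, the limit theorem is proved in Section 6, and Section 7 proves the corollary.

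## 2 The main result

Let $\mathbb T=\mathbb Ze_1+\mathbb Ze_2$ be the triangular lattice. Parallelograms are described in the basis $e_1,e_2$. Distances and diameters refer to the maximum norm $\|\cdot\|$ in this basis. Its closed balls $\Lambda_r(x)$ are called boxes, and $\Lambda_r=\Lambda_r(0)$. Constants $c,C$, and those implicit in $\asymp$, do not depend on $\varepsilon$.

Let $(\xi_x)_{x\in\mathbb T}$ be independent and uniform on $[-1,1]$, with law $\mathbb P$. Let $\psi$ be affine on each triangle, with $\psi(x)=\xi_x$. Then $b$ is bounded and divergence free. The generator of (1.1) and its adjoint are

$$\mathcal L=\Delta+\varepsilon^{-1}b\cdot\nabla,\qquad \mathcal L^*=\Delta-\varepsilon^{-1}b\cdot\nabla .$$

We take $X^\varepsilon(0)$ uniform in the cell $[0,1)^2$, independently of $\xi$ and $W$. For a fixed flow, $E_z$ is the expectation for the process started at $z$, and $\sigma_B$ is its exit time from $B$.

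A random field is *stationary* if it is covariant under lattice translations. For such a field, $\langle\cdot\rangle$ is the expectation of its average over the cell. By classical homogenization theory [JKO, Ch. 7], there is a unique $F:\mathbb R^2\to\mathbb R^2$ with $F(0)=0$ and $\mathcal LF=0$ whose gradient is stationary, square integrable and of mean $I$. For a unit vector $p$ and $f=p\cdot F$,

$$D_\varepsilon:=\langle|\nabla f|^2\rangle=\varepsilon^{-1}\,p\cdot\langle(\varepsilon I+\psi J)\nabla f\rangle . \tag{2.1}$$

This number does not depend on $p$, by invariance under rotation by $\pi/3$. We write $F^*$ for the analogous map for $\mathcal L^*$. It has the same law as $F$.

To describe the limit, call $u$ a *first integral* if $b\cdot\nabla u=0$. For a box $B$, a bounded $\varphi$ and $\lambda>0$, let $u=S^B_\lambda\varphi$ be the first integral in $H^1_0(B)$ such that

$$\int_B(\lambda uv+\nabla u\cdot\nabla v)=\int_B\varphi v\quad\text{for all first integrals }v\in H_0^1(B).$$

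We check in Section 5 that $S_\lambda\varphi=\lim_{B\uparrow\mathbb R^2}S^B_\lambda\varphi$ exists. This is the resolvent of the averaged diffusion on the tree of streamlines, killed at infinity. Put

$$q_\lambda=1-\lambda S_\lambda1,\qquad \Phi(\lambda)=\lambda\langle q_\lambda\rangle .$$

Thus $q_\lambda$ is the Laplace transform of the explosion time.

**Theorem 2.1.** *There is a probability measure $\mu$ on $(0,\infty)$ such that*

$$\Phi(\lambda)=\int\frac{\lambda x}{\lambda+x}\,\mu(dx).$$

*Moreover, $\Phi(\lambda)\asymp\lambda^{1/3}$ for $\lambda\ge1$.*

In particular, the explosion time is finite, and $\Phi$ is the Laplace exponent of a strictly increasing subordinator $\Sigma$ without drift. Let $\tau$ have the law of the explosion time, so that $Ee^{-\lambda\tau}=\Phi(\lambda)/\lambda$. Let $\bar W$ be a planar Brownian motion, with $\tau,\Sigma,\bar W$ independent. Define the continuous processes

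$$L(t)=\inf\{s\ge0:\tau+\Sigma(s)>t\},\qquad V(t)=\bar W(2L(t)).$$

We call $L$ the local time at infinity. The jumps of $\Sigma$ represent the excursions from infinity into the vortices.

**Theorem 2.2.** *Under the joint law of the flow and the noise,*

$$D_\varepsilon^{-1/2}X^\varepsilon\Longrightarrow V\quad\text{in }C([0,\infty),\mathbb R^2)\quad\text{as }\varepsilon\to0 .$$

*The normalization satisfies $D_\varepsilon^{1/2}\asymp\varepsilon^{-5/13}$.*

**Corollary 2.3.** *The support of $dL$ has Hausdorff dimension $1/3$ almost surely. For $0<t\le1$,*

$$P(V(t)\ne0)\asymp t^{2/3},\qquad E|V(\tau+t)|^2\asymp t^{1/3}.$$

**Remark 2.4.** The order of $D_\varepsilon$ is the one predicted in [GIK], and it enters here as an intermediate step. We do not prove that $\varepsilon^{10/13}D_\varepsilon$ converges. The triangular lattice is used because its critical exponents are known up to constants.

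### An example: a spot of dye

Release a unit mass of dye in one cell and view it at the scale $D_\varepsilon^{1/2}$. Its mean distribution at time $t$ converges to the law of $V(t)$. Since $EL(t)=t$, this law has second moment $4t$, as homogenization would predict. It is nevertheless far from Gaussian. For small $t$, only a fraction of order $t^{2/3}$ has left the origin, and that fraction has mean square displacement of order $t^{1/3}$.

## 3 Auxiliary lemmas

At level $t$, call a vertex black if $\xi_x>t$ and white otherwise. An *arm* is a monochromatic path. If $t$ is not one of the values $\xi_x$, the components of $\{\psi=t\}$ are closed polygons, the streamlines. We use three known results.

**(P1)** There is $\kappa_0>0$ such that the following holds at levels $|t|\le\kappa_0n^{-3/4}$. For $1\le m\le n$, the probability of arms from distance $m$ to distance $n$ is at most

- $C(m/n)^{1/4}$ for two arms of opposite colors;
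- $C(m/n)^{5/4}$ for four alternating arms;
- $Cm/n$ for two arms of opposite colors in a lattice half-plane, around a boundary point.

Also, with probability at least $cn^{-1/4}$, the endpoints of a given edge have opposite colors and both have arms to distance $n$.

**(P2)** For $0<t\le1$, a component of $\{|\psi|>t\}$ joins $\Lambda_n$ to $\partial\Lambda_{2n}$ with probability at most $C\exp(-cnt^{4/3})$.

These statements combine Kesten's near-critical theory ([Ke], [No, §§4–7]) with the up-to-constants critical estimates in [DGLZ, Theorems 1.2 and 1.3].

**(P3)** Take a smooth Jordan domain with one black and one white boundary arc, and mesh $1/n$. The critical interface, traversed at $n^{7/4}$ edges per unit time, converges in law to a continuous curve of finite positive duration. The convergence is of the durations together with the uniformly compared, linearly reparametrized curves. This is [HLS, Theorem 1.4], with the normalization supplied by [DGLZ].

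The first two lemmas follow the pivotal-point method of [Ke] and the stability argument of [GPS]. Let $P$ be a lattice parallelogram or an annulus $\{m\le\|x\|\le n\}$. Call a vertex $x\in P$ *$r$-important* if, at level $\xi_x$, it has a black and a white arm in $P$ to distance $r$, and four alternating arms to distance $\min(r,\operatorname{dist}(x,\partial P))$. Conditions on arms of length less than one are void.

**Lemma 3.1.** *Let $r\ge1/10$ and $s\le\kappa_0r^{-3/4}$. The expected number of $r$-important vertices with $|\xi_x|\le s$ in a box of radius $r$ is at most $Csr^{3/4}$.*

*Proof.* We may assume $r\ge1$, and we condition on $\xi_x$. Let $d\le d'$ be the distances from $x$ to $\partial P$ and to the corners of $P$, truncated to $[1,r]$. If $d\le d'/10$, then $P\cap\Lambda_{d'/2}(x)$ lies in a half-plane whose boundary is within $d$ of $x$. In all cases, (P1) and independence therefore bound the probability of importance by $Cd^{-5/4}(d/d')$.

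The vertices with $d=r$ contribute at most $Cr^{3/4}$. For each $d<r$, at most $C2^j$ vertices of the box have $2^j\le d'<2^{j+1}$. Summing over $d<2^{j+1}$ and then over $j$ gives $Cr^{3/4}$. $\square$

Important vertices arise as follows. Suppose that two sets are joined in $P$ by a black path at one level, but not at a higher one. Choose a joining path whose minimal value is as large as possible, and call the vertex $x$ carrying this value the *bottleneck*. At level $\xi_x$, no black path in $P$ joins the two halves of this path. By planar duality, $x$ has four alternating arms in every box around it that lies in $P$ and whose boundary both halves reach. The same applies with the colors exchanged.

**Lemma 3.2.** *There is $\kappa_1\in(0,\kappa_0]$ such that the following holds for $s\le\kappa_1n^{-3/4}$.*

*(a) Let $\pi(m,n)$ be the probability that $\{m\le\|x\|\le n\}$ is crossed by a path in $\{\xi>-s\}$ and by a path in $\{\xi<s\}$. Then $\pi(m,n)\le C(m/n)^{1/4}$.*

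*(b) Fix an edge $yy'$. Consider the event that $\xi_y>s$, $\xi_{y'}<-s$, both endpoints have arms to $\partial\Lambda_n(y)$ at level zero, and one of them has no such arm within $\{|\xi|>s\}$. Its probability is at most $Csn^{1/2}$.*

*Proof.* In (a) we may assume $n\ge10m$. Put $\pi=1$ for degenerate annuli. If the two crossings do not both exist at level zero, one of them has a bottleneck $x$ with $|\xi_x|\le s$. Let $d\le\|x\|<2d$, with $d$ dyadic. By duality, a circuit of the opposite color passes through $x$ and surrounds the origin. Hence $x$ is $d/10$-important. Lemma 3.1 and independence give

$$\pi(m,n)\le C_0(m/n)^{1/4}+Cs\sum_{m/2<d\le n}d^{3/4}\,\pi(m,d/2)\,\pi(4d,n),$$

where we may take $C_0\ge2$. If the bound $2C_0(m/n)^{1/4}$ holds for all thinner annuli, the last term is at most $C\kappa_1C_0^2(m/n)^{1/4}$. For small $\kappa_1$, induction proves (a).

In (b) there is likewise a $d/10$-important bottleneck in $\Lambda_n(y)$, at distance about $d$ from $y$. The two level-zero arms cross the annuli inside and outside that scale. The probability is thus at most $C\sum_{d\le n}sd^{3/4}n^{-1/4}$, the sum being over dyadic $d$. $\square$

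Fix parameters $\beta,a,\kappa\in(0,1)$, and let $h=\kappa n^{-3/4}$ and $Q=[0,n]\times[0,3n]$. An edge is *steep* if one endpoint has value at least $a$ and the other at most $-a$. A *chain* is a sequence of connected vertex sets $K_0,\dots,K_j\subset Q$, with $j\le1/\beta$, such that:

- each $K_i$ has diameter at least $\beta n$ and lies in $\{\xi>2h\}$ or in $\{\xi<-2h\}$;
- $K_0$ meets the bottom of $Q$ and $K_j$ meets the top;
- consecutive sets are joined by at least $\beta n^{7/4}$ steep edges.

**Lemma 3.3.** *For every $\eta>0$ there are $\beta$, $a$ and $\kappa\le\kappa_1/2$ such that, for all large $n$, a chain exists with probability at least $1-\eta$.*

*Proof.* At level zero, take a shortest sequence $C_0,\dots,C_j$ of successively adjacent clusters of $Q$ leading from the bottom to the top. Consider the zero line of $\psi$ in $Q$ through an edge between $C_{i-1}$ and $C_i$. It crosses only edges between these two clusters, and it separates $C_0,\dots,C_{i-1}$ from $C_i,\dots,C_j$. By minimality it meets neither the bottom nor the top. It therefore joins the two long sides.

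Choose a fixed smooth domain whose lattice approximation, after rescaling, contains $Q$ and has the two columns adjacent to $Q$ in its boundary, one black and one white. Each of the $j$ lines runs between a cluster attached to the black boundary and one attached to the white boundary. It is thus part of the interface in (P3). By tightness there is $\beta_0>0$ such that, with probability at least $1-\eta/3$, each line crosses at least $2\beta_0n^{7/4}$ edges and $j\le1/\beta_0$.

Let $r=\lceil\beta n\rceil+1$. Among the crossed edges, discard those within $2r$ of $\partial Q$, those that are not steep, and those satisfying the event of Lemma 3.2(b) with radius $r$ and $s=2h$. Given the signs, the $|\xi_x|$ are independent and uniform. The expected number of discarded edges is therefore at most

$$C\big(\beta^{3/4}+a\beta^{-1/4}+\kappa\beta^{1/2}\big)n^{7/4}.$$

By Lemma 3.1, the probability that $Q$ contains an $r/3$-important vertex with $|\xi_x|\le2h$ is at most $C\kappa\beta^{-5/4}$. Choose $\beta\le\beta_0$ small, and then $a$ and $\kappa$ small. With probability at least $1-\eta$, there is no such vertex, and each line retains at least $\beta n^{7/4}$ edges.

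Work on this event. Let $I,I'\subset Q$ be connected sets of diameter at least $r-1$, each of which is the top, the bottom, or a subset of $\{\xi>2h\}$. We claim that if they are joined in $Q\cap\{\xi>0\}$, then they are joined in $Q\cap\{\xi>2h\}$.

Otherwise there is a bottleneck $x$. The half-paths, prolonged in $I$ and $I'$ when these are black, give the black arm and the four alternating arms required for $r/3$-importance. If the white arm were missing, duality would give a connected black set separating $x$ from $Q\cap\partial\Lambda_{r/3}(x)$. This set would join $I$ to $I'$ around $x$, which is impossible. So $x$ is important, a contradiction.

The claim also holds with the signs reversed. Hence all endpoints in $C_i$ of retained edges lie in one cluster $K_i$ of $C_i\cap\{|\xi|>2h\}$, and $K_0$ and $K_j$ reach the bottom and the top. If $j=0$, apply the claim to these two sides. $\square$

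By a *solution* we mean a weak solution of $\mathcal Lf=0$ or of $\mathcal L^*f=0$. Since $b$ is bounded, solutions belong to $W^{2,p}_{\rm loc}$ for all finite $p$, and are $C^1$. In a box, a solution has a *conjugate* $g$, defined by

$$\nabla g=\psi\nabla f\mp\varepsilon J\nabla f, \tag{3.1}$$

with the upper sign for $\mathcal L$. For any constant $t$, the function $g-tf$ solves the divergence-form equation with matrix $(\varepsilon I\mp(\psi-t)J)/(\varepsilon^2+(\psi-t)^2)$. Indeed, its flux is $\mp J\nabla f$. Thus $f$ and every $g-tf$ obey the maximum principle. From now on,

$$R=\lfloor\varepsilon^{-4/13}\rfloor .$$

**Lemma 3.4.** *Let $0<m\le R$ and $N\ge1$. With probability at least $1-Ce^{-cN}$, every solution in $\Lambda_{2Nm}$ satisfies*

$$\Big(\operatorname*{osc}_{\Lambda_{Nm}}f\Big)^2\le Cm^{-5/2}\int_{\Lambda_{2Nm}\setminus\Lambda_{Nm}}|\nabla f|^2 .$$

*If $m=R$ and $\varepsilon$ is small, the same bound holds for the oscillation of $R^{3/4}g$. The boxes may have any fixed center.*

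*Proof.* For bounded $m$, use $\operatorname{osc}_{\Lambda_{Nm}}f\le\int_{\partial\Lambda_s}|\nabla f|$, average over $s\in(Nm,2Nm)$, and apply Cauchy–Schwarz. We may therefore assume that $m$ is large. We may also assume that $N$ is large, by increasing $C$.

*Step 1: a counting inequality.* Tile an annulus around a box $B$ by congruent parallelograms, some of them marked. Suppose that every crossing of the annulus by distinct, successively touching tiles contains at least $k$ marked ones. If $w$ is continuous and obeys the maximum principle in the filled annulus, then

$$k\operatorname*{osc}_Bw\le\sum_{\text{marked tiles}}\operatorname{osc}w . \tag{3.2}$$

To see this, let $\min_Bw<s<\max_Bw$. The tiles on which $w$ takes the value $s$ contain a crossing. Otherwise $w-s$ would have a constant sign on a circuit around $B$. Integrating in $s$ gives (3.2).

Suppose that the marks have a fixed range of dependence and probability close enough to one. If the width and radius of the annulus are of order $N$ tiles, the Peierls path count shows that $k=cN$ is admissible with probability at least $1-Ce^{-cN}$.

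*Step 2: regular boxes.* Let $n=\lfloor m/k_1\rfloor$, with $k_1$ chosen below. Mark a lattice tile of side $n$ if the four $n\times3n$ parallelograms surrounding it contain lengthwise chains. Fix the parameters in Lemma 3.3 so that Step 1 applies.

Let $\Gamma$ be the union of the streamlines of diameter at least $\beta n$ at levels in $[-2h,2h]$. Conditioning on the triangle containing $z$ and using (P1), we obtain $\mathbb P(z\in\Gamma)\le Chn^{-1/4}\le C/n$.

Call $\Lambda_m$ *regular* if:

- every crossing of $\Lambda_{3m/2}\setminus\Lambda_m$ contains a marked tile;
- no component of $\{|\psi|>h\}$ joins $\Lambda_{2m}$ to $\partial\Lambda_{4m}$;
- $|\Gamma\cap\Lambda_{4m}|\le k_2m$.

This event depends only on the values in $\Lambda_{5m}$. By Step 1, (P2) and Markov's inequality, its probability is as close to one as we wish when $k_1$, and then $k_2$, are large.

*Step 3: the estimate in a regular box.* Put $U=(f,g/h)$ and $\mathcal I=\int_{\Gamma\cap\Lambda_{4m}}|\nabla f|$. Let $\mathcal K$ be the component of $\{\psi\ge2h\}$ containing a positive member of one of the chains. For almost every $t\in(h,2h)$, the component of $\{\psi>t\}$ containing $\mathcal K$ has as its outer boundary a streamline $\gamma_t\subset\Gamma\cap\Lambda_{4m}$. On this streamline, (3.1) gives $|\nabla(g-tf)|=\varepsilon|\nabla f|$. By the maximum principle, for $z,z'\in\mathcal K$,

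$$\big|g(z)-g(z')-t\,(f(z)-f(z'))\big|\le\varepsilon\int_{\gamma_t}|\nabla f| .$$

Integrate over $t\in(h,2h)$. The left side becomes at least $ch^2|U(z)-U(z')|$. By the coarea formula, the right side becomes at most $C\varepsilon\mathcal I$. Since $\varepsilon\le n^{-13/4}$,

$$\operatorname*{osc}_{\mathcal K}U\le Cn^{-7/4}\mathcal I .$$

Negative members are treated in the same way.

Next take a steep edge between consecutive members, and an adjacent triangle $T$ within the parallelogram. The streamlines through $T\cap\{|\psi|\le2h\}$ separate the two members, so they belong to $\Gamma$. On this set $|\nabla U|\le C|\nabla f|$. Consider the segments in $T$ parallel to the edge on which the third vertex has barycentric weight less than $a/4$. Each runs from $\{\psi\ge2h\}$ to $\{\psi\le-2h\}$. By Fubini's theorem, on one of them the variation of $U$ between these sets is at most $C\int_{T\cap\Gamma}|\nabla f|$. There are at least $\beta n^{7/4}$ edges to choose from, so for some edge this is at most $Cn^{-7/4}\mathcal I$.

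Each chain thus yields a lengthwise crossing on which $U$ oscillates by at most $Cn^{-7/4}\mathcal I$. Four such crossings surround a marked tile, and the maximum principle extends the bound to the tile. Now (3.2) and Cauchy–Schwarz give

$$\operatorname*{osc}_{\Lambda_m}U\le Cm^{-7/4}\mathcal I\le Cm^{-5/4}\Big(\int_{\Lambda_{4m}}|\nabla f|^2\Big)^{1/2}. \tag{3.3}$$

*Step 4.* Tile $\Lambda_{5Nm/3}\setminus\Lambda_{4Nm/3}$ by boxes of radius $m$, and mark the regular ones. Apply (3.2) with $k=cN$, then (3.3), and then Cauchy–Schwarz over the $O(N^2)$ tiles. $\square$

## 4 A simpler case: the steady equation

We first study $\mathcal Lf=0$, where the time lost in the vortices plays no role. Fix a unit vector $p$, let $f=p\cdot F$, and let $g$ be its conjugate with $g(0)=0$. Put

$$U=(f,R^{3/4}g),\qquad M=\langle\nabla U\rangle,\qquad \ell=D_\varepsilon^{1/2}.$$

By (2.1) and (3.1),

$$|\det\nabla U|=\varepsilon R^{3/4}|\nabla f|^2,\qquad|\det M|=\varepsilon R^{3/4}D_\varepsilon . \tag{4.1}$$

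**Lemma 4.1.** *For small $\varepsilon$, we have $D_\varepsilon\asymp R^{5/2}$, the matrices $M$ and $M^{-1}$ are bounded, and*

$$\mathbb E\Big(R^{-1}\operatorname*{osc}_{\Lambda_R}U\Big)^{3/2}\le C. \tag{4.2}$$

*Proof.* Put $d=D_\varepsilon R^{-5/2}$. Split according to the least integer $N$ for which the event of Lemma 3.4 holds with $m=R$. Hölder's inequality bounds the left side of (4.2) by

$$C\sum_Ne^{-cN}(N^2d)^{3/4}\le Cd^{3/4}.$$

Stationarity of the gradient gives $\mathbb EU(Re_i)=RMe_i$, so $|M|\le Cd^{1/2}$. The first row of $M$ is $p$, and $|\det M|\asymp d$. Hence $1+d\le C|M|\le Cd^{1/2}$, which forces $d\asymp1$. $\square$

In particular, $\ell\asymp\varepsilon^{-5/13}$ and $\ell/R\to\infty$.

**Lemma 4.2.** *As $\varepsilon\to0$, in probability, $\ell^{-1}F(\ell y)\to y$ locally uniformly, and*

$$D_\varepsilon^{-1}(\nabla F_i\cdot\nabla F_j)(\ell y)\,dy\to\delta_{ij}\,dy$$

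*vaguely. The same holds for $F^*$.*

*Proof.* *Step 1: a criterion.* Let $N\to\infty$ as $\varepsilon\to0$. Let $\bar U=(\bar f,R^{3/4}\bar g)$ be formed from a random solution in $\Lambda_{2NR}$. Suppose that it satisfies the moment bound (4.2) on every tile of $R\mathbb T$, and that

$$\max_{x\in\mathbb T\cap\Lambda_{2N}}\mathbb E|\bar U(Rx)-RMx|=o(NR). \tag{4.3}$$

Then $\bar U(NRy)/(NR)-My\to0$ in probability, uniformly on compact subsets of the interior of $\Lambda_2$.

Indeed, fix a line of $R\mathbb T$. By Hölder's inequality, the oscillation of the rescaled map on its segments of length $\delta\ge1/N$ is at most $\delta^{1/3}$ times a tight random variable. With (4.3), this gives uniform convergence on any finite family of such lines. The maximum principle extends it to the small parallelograms between them.

By Brouwer's theorem, the image under $\bar U$ of a sub-box of size comparable to $NR$ covers all but a fraction $o(1)$ of its image under $M$. By the area formula and (4.1), the average of $|\nabla\bar f|^2$ over that box is at least $(1-o(1))D_\varepsilon$, in probability.

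*Step 2: conditioning on a box.* It suffices to argue along a subsequence of any sequence $\varepsilon\to0$. For $i=1,2$, the variables

$$R^{-1}\big(U((j+1)Re_i)-U(jRe_i)\big)-Me_i,\qquad j\in\mathbb Z,$$

form a centered stationary sequence, bounded in $L^{3/2}$. Pass to a subsequence along which both sequences converge in law. Let $Y_j$ be the average of the first $j$ terms. The mean ergodic theorem for the limiting sequence gives

$$\lim_{j\to\infty}\lim_{j'\to\infty}\lim_{\varepsilon\to0}\mathbb E|Y_j-Y_{j'}|=0. \tag{4.4}$$

Fix $N$, and let $\mathcal F$ be generated by the values in any box of radius $2NR$. Its translates $\mathcal F_1,\dots,\mathcal F_k$ by successive multiples of $5NRe_i$ are independent. There are $\mathcal F_l$-measurable unit vectors $\zeta_l$ such that

$$\frac1k\sum_l\mathbb E\big|\mathbb E[Y_{j'}|\mathcal F_l]\big|=\mathbb E\Big[Y_{j'}\cdot\frac1k\sum_l(\zeta_l-\mathbb E\zeta_l)\Big]\le Ck^{-1/2}.$$

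These translations change $Y_{j'}$ by at most $CkN/j'$ in $L^1$. Hence $\mathbb E[Y_{j'}|\mathcal F]\to0$ in $L^1$ as $j'\to\infty$, uniformly in $\varepsilon$ and in the position of the box.

Now let $\mathcal F$ correspond to $\Lambda_{2NR}$, and put $\bar U=\mathbb E[U|\mathcal F]$. The coefficients in this box are $\mathcal F$-measurable, so $\bar U$ is formed from a solution $\bar f$ there. It inherits (4.2) by Jensen's inequality. Join $0$ to $x$ by two lattice segments and use (4.4) on each. This shows that (4.3) holds if $N\to\infty$ slowly enough. We also require $N=o(\ell/R)$.

*Step 3: removing the conditioning.* By orthogonality and Step 1,

$$\mathbb E\int_{\Lambda_{2NR}}|\nabla f-\nabla\bar f|^2=D_\varepsilon|\Lambda_{2NR}|-\mathbb E\int_{\Lambda_{2NR}}|\nabla\bar f|^2=o(D_\varepsilon N^2R^2).$$

Lemma 3.4, applied to $f-\bar f$, gives $\operatorname{osc}_{\Lambda_{NR}}(U-\bar U)=o(NR)$ in probability. Thus $Y_N\to0$ in probability, and in $L^1$ by (4.2).

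Cut segments of length $O(\ell)$ into pieces of length $NR$ and use stationarity. It follows that $U$ itself satisfies (4.3) on every box of size comparable to $\ell$. Step 1 gives the first assertion.

Step 1 also shows that the average of $|\nabla f|^2/D_\varepsilon$ over such a box is at least $1-o(1)$ in probability. This average is nonnegative and its mean tends to one, so it tends to one in $L^1$. Polarization in $p$ gives the second assertion. $\square$

The next lemma rules out delays at the scales between $1$ and $\ell$. Let $G_r(z,y)$ be the Dirichlet Green function of $-\mathcal L$ in $\Lambda_r$.

**Lemma 4.3.** *Let $n,N\ge1$. With probability at least $1-Ce^{-cN}$, for all $\|z\|\le n/4$ and $n\le\|y\|\le r$,*

$$G_r(z,y)+G_r(y,z)\le CN^{5/2}n^{-1/4}\|y\|^{-9/4}+C\ell^{-2}\log\frac{4r}{\|y\|}. \tag{4.5}$$

*On the same event,*

$$E_z(\sigma_{\Lambda_r}-\sigma_{\Lambda_n})\le CN^{5/2}n^{-1/2}+Cr^2/\ell^2 . \tag{4.6}$$

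*Proof.* Let $G$ be a Green function of $-\mathcal L$ or $-\mathcal L^*$ with a fixed pole. Test its equation with truncations of $G$. The drift term vanishes, and we get $\int_{\{s<G<s'\}}|\nabla G|^2\le s'-s$. So the energy of $G$ on any box avoiding the pole is at most its oscillation there.

Let $\Lambda_{2\rho}(x)$ lie inside the domain and avoid the pole, and let $m\le\min(R,\rho)$. We claim that, with probability at least $1-Ce^{-c\rho/m}$, every such $G$ satisfies

$$\operatorname*{osc}_{\Lambda_\rho(x)}G\le Cm^{-5/2}. \tag{4.7}$$

Let $O_j$ be the oscillation on $\Lambda_{(2-2^{-j})\rho}(x)$. Cover this box by $C4^j$ boxes of radius $2^{-j-2}\rho$ centered in it. Apply Lemma 3.4 to each, with $4^{-j-1}m$ in place of $m$. The failure probabilities sum to at most $Ce^{-c\rho/m}$, and otherwise

$$O_j^2\le C^{j+1}m^{-5/2}O_{j+1}\qquad\text{for all }j\ge0.$$

The $O_j$ are bounded, so iteration gives (4.7).

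For $\rho=2^in$, $i\ge0$, cover $\Lambda_{2\rho}\setminus\Lambda_\rho$ by boundedly many boxes of radius $\rho/4$. Apply (4.7) with $m=\min\big(R,\,n^{1/10}\rho^{9/10}/(4N)\big)$. The total failure probability is at most $Ce^{-cN}$. Otherwise $G=G_{8r}(z,\cdot)$ oscillates on each such annulus with $\rho\le2r$ by at most

$$CN^{5/2}n^{-1/4}\rho^{-9/4}+C\ell^{-2}.$$

By the maximum principle, $G_r(z,\cdot)\le G-\min_{\partial\Lambda_r}G$. Summing over the annuli between $\|y\|$ and $r$ proves the bound for $G_r(z,y)$. The adjoint argument bounds $G_r(y,z)$.

The left side of (4.6) equals $\int(G_r-G_n)(z,y)\,dy$. On $\Lambda_n$ the integrand is at most $\max_{\partial\Lambda_n}G_r(z,\cdot)$. Integrating (4.5) now gives (4.6). $\square$

## 5 Proof of Theorem 2.1

*The averaged resolvent.* We recall a standard argument (compare [BHN]). Let $u_\varepsilon\in H^1_0(B)$ solve $(\lambda-\mathcal L)u_\varepsilon=\varphi$. The energy identity bounds $u_\varepsilon$ in $H_0^1(B)$. Multiplying the equation by $\varepsilon$ shows that every weak limit is a first integral. Testing against a first integral removes the drift term. Therefore

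$$u_\varepsilon\to S^B_\lambda\varphi\quad\text{in }L^2(B). \tag{5.1}$$

It follows that $\lambda S_\lambda^B$ is sub-Markovian, and that $S^B_\lambda\varphi$ increases with $B$ for $\varphi\ge0$. Hence $S_\lambda$ exists, preserves stationarity and satisfies the resolvent identity. It is symmetric for Lebesgue measure. Summing over cells and using stationarity, it is also symmetric for $\langle\cdot\rangle$.

Thus $\lambda S_\lambda$ is a self-adjoint contraction on square integrable stationary fields. By the spectral theorem, the cyclic subspace of $1$ is $L^2(\mu)$ for a probability measure $\mu$ on $[0,\infty]$, and in this representation

$$S_\lambda=\frac1{\lambda+x},\qquad q_\lambda=\frac x{\lambda+x}. \tag{5.2}$$

With probability at least $1-Ce^{-cN}$, the event of Lemma 4.3 occurs for infinitely many $\varepsilon=1/k$. The energy identity bounds $\int_{\Lambda_n}E_z\sigma_{\Lambda_n}\,dz$ uniformly in $\varepsilon$. By (4.6) and (5.1), on this event $\int_{\Lambda_{n/4}}S_\lambda1$ stays bounded as $\lambda\to0$. Since $n$ and $N$ are arbitrary, $\lambda S_\lambda1\to0$, which means that $\mu(\{0\})=0$. The upper bound below gives $\mu(\{\infty\})=0$.

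*The upper bound.* Let $\psi^*(z)$ be the infimum of $\sup|\psi|$ over paths from $z$ to infinity. This is a first integral, with Lipschitz constant at most that of $\psi$. For fixed $t>0$, (P2) shows that the components of $\{\psi^*>t\}$ are the outermost components of $\{|\psi|>t\}$ with their holes filled. In particular they are bounded.

If $\psi^*(z)<s$, then $|\psi(z)|<s$, and no circuit in $\{\xi\ge s\}$ or in $\{\xi\le-s\}$ surrounds $z$. Duality and Lemma 3.2(a), with $n\asymp s^{-4/3}$, give

$$\mathbb P(\psi^*(z)<s)\le Cs\cdot s^{1/3}.$$

Put $u=\min\big(1,(2-2\psi^*/s)_+\big)$. Among first integrals $v\in H^1_0(B)$, the functional $\int_B(\lambda(1-v)^2+|\nabla v|^2)$ is minimized by $\lambda S^B_\lambda1$. Its minimum is $\lambda\int_B(1-\lambda S_\lambda^B1)\ge\lambda\int_Bq_\lambda$. Take $v=1-u$ on the components of $\{\psi^*>s/2\}$ inside $B$, and $v=0$ elsewhere. The components meeting $\partial B$ occupy an expected area $o(|B|)$ in $B$. Hence

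$$\Phi(\lambda)\le\langle\lambda u^2+|\nabla u|^2\rangle\le C(\lambda+s^{-2})s^{4/3}.$$

The choice $s=\lambda^{-1/2}$ gives $\Phi(\lambda)\le C\lambda^{1/3}$.

*The lower bound.* Let $n$ be large. Let $A$ be the set of $z\in\Lambda_{n/4}$ with $|\psi(z)|\le\kappa_0(10n)^{-3/4}$ whose streamline leaves $\Lambda_{4n}$.

At each of these levels, consider edges in $\Lambda_{n/5}$ whose endpoints have values above $1/2$ and below $-1/2$, and arms to distance $10n$. By (P1), their expected number is at least $cn^{7/4}$. Each is crossed by a piece of streamline in $A$ of length at least $c$. The coarea formula gives $\mathbb E|A|\ge cn$.

For $d=\|z-z'\|\ge10$, condition on the two triangles containing $z$ and $z'$. Use two arms around each point up to distance $d/3$, and two arms from $2d$ to $n$. This gives

$$\mathbb P(z,z'\in A)\le Cn^{-3/2}d^{-1/2}(d/n)^{1/4}.$$

For $d<10$ the probability is at most $C/n$. Hence $\mathbb E|A|^2\le Cn^2$, and $\mathbb P(|A|\ge c_1n)\ge c_1$ for some $c_1>0$.

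Fix $N$ so large that, with probability at least $1-c_1/4$, Lemma 4.3 applies for both $n$ and $4n$ along a sequence $\varepsilon\to0$. On this event, for bounded $\varphi\ge0$ and $\lambda'>0$,

$$S_{\lambda'}\varphi\le C\int n^{-1/4}(n+\|y\|)^{-9/4}\varphi(y)\,dy\quad\text{a.e. on }A. \tag{5.3}$$

For the part of $\varphi$ outside $\Lambda_n$, this follows directly from (4.5) and (5.1). For the part inside, these results give the bound at points outside $\Lambda_{4n}$. A first integral is constant along almost every streamline, so the bound carries over to $A$.

The resolvent identity reads $S_\lambda1=S_{\lambda'}(q_\lambda+\lambda'S_\lambda1)$. Apply (5.3) and let $\lambda'\to0$. On $A$, this bounds $1-q_\lambda$ by a random variable of mean at most $Cn^{-1/2}\Phi(\lambda)$. Also, $\int_{\Lambda_n}q_\lambda$ has mean at most $Cn^2\Phi(\lambda)/\lambda$.

By Markov's inequality, with positive probability (5.3) holds, $|A|\ge c_1n$, and both variables are at most a constant times their means. Averaging $1=(1-q_\lambda)+q_\lambda$ over $A$ yields

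$$1\le C\Phi(\lambda)\big(n^{-1/2}+n/\lambda\big).$$

Taking $n\asymp\lambda^{2/3}$ gives $\Phi(\lambda)\ge c\lambda^{1/3}$. $\square$

## 6 Proof of Theorem 2.2

For $\theta\in\mathbb R^2$ and a stationary $\varphi$, set

$$S^{\varepsilon,\theta}_\lambda\varphi(z)=E_z\int_0^\infty e^{-\lambda t+i\theta\cdot(X^\varepsilon(t)-z)/\ell}\varphi(X^\varepsilon(t))\,dt .$$

Lebesgue measure is invariant for (1.1), so this operator has norm at most $1/\lambda$ on square integrable stationary fields. Its limit has the structure of a double-porosity model, as in [ADH].

**Lemma 6.1.** *For bounded stationary $\varphi$, in mean square,*

$$S^{\varepsilon,\theta}_\lambda\varphi\to S^\theta_\lambda\varphi:=S_\lambda\varphi+\frac{\langle q_\lambda\varphi\rangle}{\Phi(\lambda)+|\theta|^2}\,q_\lambda .$$

*Proof.* The function $u=e^{i\theta\cdot z/\ell}S^{\varepsilon,\theta}_\lambda\varphi$ solves

$$(\lambda-\mathcal L)u=e^{i\theta\cdot z/\ell}\varphi,\qquad |u|+|\mathcal Lu|\le C. \tag{6.1}$$

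A tilde denotes evaluation at $z=\ell y$. Put $\hat F=\tilde F^*/\ell$ and $\nu_\varepsilon(dy)=|\nabla F^*|^2(\ell y)\,dy/(2D_\varepsilon)$.

*Step 1: fixing the flow.* For $z$ in the cell of $x\in\mathbb T$, let $\sigma=\sigma_{\Lambda_n(x)}$. By (5.1), we can let $n\to\infty$ so slowly that $n=o(\ell)$ and, in mean square,

$$E_z\int_0^\sigma e^{-\lambda t}\varphi(X^\varepsilon(t))\,dt\to S_\lambda\varphi(z),\qquad E_ze^{-\lambda\sigma}\to q_\lambda(z). \tag{6.2}$$

Call $z$ exceptional if the event of Lemma 4.3 around $x$, with $N=n^{1/10}$, fails. Any sequence $\varepsilon\to0$ has a subsequence along which, almost surely:

- the limits in Lemma 4.2 hold;
- the errors in (6.2) and the indicator of the exceptional set tend to zero in $L^1_{\rm loc}(dy)$;
- Lemma 3.4, with $m=R$, eventually applies to each box with rational center and radius in the variable $y$.

Fix such a flow, for which the ergodic theorem also holds for $\varphi$, $S_\lambda\varphi$ and $q_\lambda$.

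For $\Psi\in C_c^\infty$, regard $\Psi(\hat F)$ as zero outside a fixed neighborhood of the support of $\Psi$. For small $\varepsilon$ this is an admissible test function. In the variable $z$,

$$\mathcal L^*\big[\Psi(F^*/\ell)\big]=D_\varepsilon^{-1}\sum_{i,j}\partial_{ij}\Psi(F^*/\ell)\,\nabla F_i^*\cdot\nabla F_j^* . \tag{6.3}$$

*Step 2: harmonic replacement.* Tile the $y$-plane by boxes $Q$ of dyadic radius $\delta$. Let $B=\ell\,(2Q)$, where $2Q$ is the concentric double. Let $H$ solve $\mathcal LH=0$ in $B$ with $H=u$ on $\partial B$. By (6.1),

$$|H|\le C,\qquad |u(z)-H(z)|\le CE_z\sigma_B . \tag{6.4}$$

Test $\mathcal L|H|^2=2|\nabla H|^2$ with a cutoff as in (6.3). The energy of $H$ in $\ell\,(\tfrac32Q)$ is then at most $CD_\varepsilon$. Among $k$ successive dyadic annuli in this box, one carries energy at most $CD_\varepsilon/k$. By Lemmas 3.4 and 4.1, $H$ oscillates by at most $Ck^{-1/2}$ inside that annulus. So the functions $\tilde H$ are asymptotically equicontinuous near $Q$. Along a further subsequence they converge uniformly on every $Q$, for every $\delta$. Call the resulting piecewise continuous limit $H^\delta$.

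*Step 3: two approximations of $u$.* Let $f^*$ be a component of $F^*$, and let $w\in H_0^1(B)$ solve $-\mathcal L^*w=2|\nabla f^*|^2$. The function $(\operatorname{osc}_Bf^*)^2-(f^*-\min_Bf^*)^2$ is nonnegative and solves the same equation. Hence $w\le(\operatorname{osc}_Bf^*)^2\le C\delta^2\ell^2$. By duality,

$$2\int_B|\nabla f^*|^2E_z\sigma_B\,dz=\int_Bw\le C\delta^2\ell^2|B| .$$

Together with (6.4), this gives

$$\limsup_{\varepsilon\to0}\int_Q|\tilde u-H^\delta|\,d\nu_\varepsilon\le C\delta^2|Q| . \tag{6.5}$$

For the second approximation, stop (6.1) at $\sigma$:

$$u(z)=E_z\int_0^\sigma e^{-\lambda t+i\theta\cdot X^\varepsilon(t)/\ell}\varphi(X^\varepsilon(t))\,dt+E_z\big[e^{-\lambda\sigma}u(X^\varepsilon(\sigma))\big].$$

If $z\in\ell Q$ is not exceptional, then (6.4), the strong Markov property and (4.6) give

$$E_z|u-H|(X^\varepsilon(\sigma))\le CE_z(\sigma_B-\sigma)\le C(n^{-1/4}+\delta^2).$$

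By equicontinuity, $H(X^\varepsilon(\sigma))-H(z)\to0$ uniformly. Using (6.2), we obtain

$$\limsup_{\varepsilon\to0}\int_Q\big|\tilde u-e^{i\theta\cdot y}\widetilde{S_\lambda\varphi}-\tilde q_\lambda H^\delta\big|\,dy\le C\delta^2|Q| . \tag{6.6}$$

*Step 4: the limit equation.* Since $\nu_\varepsilon\to dy$, (6.5) shows that $H^\delta$ is Cauchy in $L^1_{\rm loc}$ as $\delta\to0$. Let $\bar u$ be its bounded limit. Test (6.1) with $\Psi(\hat F)$, and let $\varepsilon\to0$ and then $\delta\to0$. For the term containing $\mathcal L$, use (6.3), (6.5) and Lemma 4.2. For the other terms, use (6.6) and the ergodic theorem. The result is

$$\Phi(\lambda)\bar u-\Delta\bar u=\big(\langle\varphi\rangle-\lambda\langle S_\lambda\varphi\rangle\big)e^{i\theta\cdot y}=\langle q_\lambda\varphi\rangle e^{i\theta\cdot y}.$$

As $\Phi(\lambda)>0$, the only bounded solution is $\bar u=\langle q_\lambda\varphi\rangle e^{i\theta\cdot y}/(\Phi(\lambda)+|\theta|^2)$. In particular, it does not depend on the subsequence taken in Step 2.

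By (6.6), $(S^{\varepsilon,\theta}_\lambda\varphi-S^\theta_\lambda\varphi)(\ell y)\to0$ in $L^1_{\rm loc}$, almost surely. Boundedness and stationarity turn this into convergence in mean square. $\square$

*Proof of Theorem 2.2.* The order of the normalization is given by Lemma 4.1. By the Itô–Krylov formula and stationarity,

$$Z^\varepsilon(t)=\ell^{-1}\big(F(X^\varepsilon(t))-F(X^\varepsilon(0))\big)$$

is a martingale with $E|Z^\varepsilon(t)-Z^\varepsilon(s)|^2=4|t-s|$. Stop when $X^\varepsilon/\ell$ leaves a large box, and apply Doob's inequality and Lemma 4.2. This shows that $Z^\varepsilon-X^\varepsilon/\ell\to0$ locally uniformly, in probability.

For $t_j=s_1+\dots+s_j$, let

$$\chi_\varepsilon(s_1,\dots,s_k)=E\exp\Big(i\sum_j\theta_j\cdot\big(X^\varepsilon(t_j)-X^\varepsilon(t_{j-1})\big)/\ell\Big).$$

By the Markov property and Lemma 6.1, its Laplace transform in $(s_1,\dots,s_k)$ satisfies

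$$\big\langle S^{\varepsilon,\theta_1}_{\lambda_1}\cdots S^{\varepsilon,\theta_k}_{\lambda_k}1\big\rangle\to\big\langle S^{\theta_1}_{\lambda_1}\cdots S^{\theta_k}_{\lambda_k}1\big\rangle . \tag{6.7}$$

To identify the right side, take a Poisson process of triples $(s,x,\zeta)$ with intensity $ds\;x\mu(dx)\;xe^{-x\zeta}d\zeta$. A triple is a trap of rate $x$ and duration $\zeta$, met at local time $s$. The sum of the durations up to local time $s$ is a version of $\Sigma(s)$. Precede these traps by one whose rate has law $\mu$ and whose duration is exponential with that rate. This duration is a version of $\tau$.

Let $Y(t)$ be the rate of the trap occupied at time $t$. The compensation formula gives

$$E\Big[\int_0^\infty e^{-\lambda t-|\theta|^2L(t)}\varphi(Y(t))\,dt\,\Big|\,Y(0)=x\Big]=\frac{\varphi(x)}{\lambda+x}+\frac{x}{\lambda+x}\cdot\frac{\int\frac{x'\varphi(x')}{\lambda+x'}\mu(dx')}{\Phi(\lambda)+|\theta|^2}.$$

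By (5.2), this is $S_\lambda^\theta$ acting on $L^2(\mu)$. The durations are memoryless, so the construction restarts from $Y$ at independent exponential times. The right side of (6.7) is therefore the Laplace transform of

$$E\exp\Big(-\sum_j|\theta_j|^2\big(L(t_j)-L(t_{j-1})\big)\Big).$$

As in [PS], conditioning on the local time shows that this is the joint characteristic function of the increments of $V$.

The variance identity for $Z^\varepsilon$ makes the $\chi_\varepsilon$ asymptotically equicontinuous. Uniqueness of Laplace transforms now gives convergence of the finite-dimensional distributions of $X^\varepsilon/\ell$, and of $Z^\varepsilon$, to those of $V$.

Finally, we use a theorem of Aldous [Al]: martingales that are uniformly integrable at each time, and whose finite-dimensional distributions converge to those of a continuous martingale, converge weakly as processes. It applies to both components of $Z^\varepsilon$, and so gives tightness. Hence $X^\varepsilon/\ell\Rightarrow V$. $\square$

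## 7 Proof of Corollary 2.3

Almost surely, $V(t)\ne0$ exactly when $\tau<t$. Since $\tau$ is a mixture of exponential variables,

$$P(\tau<t)=\int(1-e^{-xt})\,\mu(dx)\asymp\int\frac{xt}{1+xt}\,\mu(dx)=t\,\Phi(1/t)\asymp t^{2/3}.$$

We use two facts on subordinators [Be, Ch. III]. The renewal function at $t$ is comparable to $1/\Phi(1/t)$, and the range has Hausdorff dimension $\liminf_{\lambda\to\infty}\log\Phi(\lambda)/\log\lambda$. Now $E|V(\tau+t)|^2$ is four times the renewal function of $\Sigma$, and the support of $dL$ is the closed range of $\tau+\Sigma$. Theorem 2.1 gives both remaining assertions. $\square$
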